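# Arnold diffusion for a fixed analytic perturbation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the nearly integrable Hamiltonians
$$H=\tfrac12(y^2+I^2)+\varepsilon(\cos x-1)\bigl(1+\mu g(\varphi,t)\bigr),$$
with $\mu\ne0$ small but independent of $\varepsilon$. For generic real analytic $g$, we prove that there are orbits with $I(t)\to\infty$ for every $\varepsilon>0$. For Arnold's original choice $g=\sin\varphi+\cos t$, we prove the same for every small $\mu\neq0$ and all but countably many $\varepsilon$. No asymptotic formula for the splitting of separatrices is needed.

## 1. Introduction

Let $h$ be a convex integrable Hamiltonian. Is there a real analytic $f$, independent of $\varepsilon$, such that the actions of $h+\varepsilon f$ drift by an amount of order one for every small $\varepsilon$? We construct such systems in two and a half degrees of freedom, within the family
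$$H=\tfrac12(y^2+I^2)+\varepsilon(\cos x-1)\bigl(1+\mu g(\varphi,t)\bigr),\qquad x,\varphi,t\in\mathbb T=\mathbb R/2\pi\mathbb Z. \tag{1}$$

### Previous results

- Arnold [1] proved drift for $g=\sin\varphi+\cos t$ when $\mu$ is exponentially small in $\varepsilon$. Bessi [2] gave a variational proof with $\mu\le e^{-C/\sqrt\varepsilon}$. In these results the perturbation changes with $\varepsilon$. The restriction on $\mu$ is discussed in [3], and its removal is recorded as open in [4].
- Polynomially small coupling has been treated for systems with three time scales [5, 6]. Exponentially small splitting of individual tori is studied in [7, 8], and formally for $\mu=\varepsilon$ in [9]. These results do not give drift of order one in (1).
- Diffusion for generic perturbations of convex systems is known in finite smoothness [10, 11, 12].
- In the analytic category, genericity is known when the unperturbed system is already hyperbolic [13, 14]. Fayad, Paradela, Saprykina and Seara [15] recently constructed analytic families $G_0+\varepsilon g_0+\varepsilon^2g_1+\mu g_2$, for an open dense set of integrable $G_0$, with drift along a sequence $(\varepsilon_n,\mu_n)\to0$.

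### New results

Call (1) **globally unstable** if both of the following hold.

1. For any sequences $I_j\in\mathbb R$ and $\delta_j>0$, some orbit satisfies $|I(t_j)-I_j|<\delta_j$ at times $t_1<t_2<\cdots$.
2. Some orbit satisfies $I(t)\to+\infty$ as $t\to+\infty$.

Let $\mathcal X_\sigma$ be the separable Banach space of real functions on $\mathbb T^2$ that extend holomorphically to $|\operatorname{Im}\theta_i|<4\sigma$ and continuously to the closure, with the supremum norm.

**Theorem A.** *For any $\sigma,R>0$ there are $\mu_0>0$ and a residual subset of the ball $\|g\|<R$ in $\mathcal X_\sigma$ with the following property. For $g$ in this subset, (1) is globally unstable for every $\varepsilon>0$ and every $0<|\mu|<\mu_0$.*

**Theorem B.** *Let $g=\sin\varphi+\cos t$. There is an absolute constant $\mu_0>0$ such that (1) is globally unstable in each of the following cases:*

- *(a) for every fixed $0<|\mu|<\mu_0$ and all but countably many $\varepsilon>0$;*
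- *(b) for every fixed $\varepsilon>0$ and all but countably many $\mu\in(-\mu_0,\mu_0)$;*
- *(c) for $\mu=\varepsilon^p<\mu_0$ and all but countably many $\varepsilon$, provided $p>0$ lies outside a countable set.*

We do not prove that the exceptional sets in Theorem B are empty, and we do not estimate the drift time. The genericity in Theorem A is within the class (1).

### Method

Baldomá, M.-Seara and Moreno [4] study a rapidly forced pendulum using two observations. First, the relevant functions are holomorphic in $\mu$ on a disc independent of $\varepsilon$, so the Schwarz lemma controls their remainders. Second, a harmonic cannot appear before order $\mu^n$, where $n$ is the least number of harmonics of $g$ that sum to it.

We use the first observation in Lemma 4. In Lemma 5 we apply the second to the Floquet exponent of the torus $I=p/q$, and find a resonant harmonic of size at least $e^{-Cq}$. If uncountably many tori could obstruct the drift, Gevrey regularity in the frequency would force that harmonic to be $O(e^{-cq^2})$. The remaining countably many tori are handled by analyticity in $(\varepsilon,\mu)$.

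Section 4 follows the variational approach of [2, 16]. The count of minimizers in Section 5 is in the spirit of [17].

## 2. Half-orbits

Put $\nu=\varepsilon^{-1/2}$, $t=\nu s$ and $a=1+\mu g$. With $'=d/ds$, we have $I=\varphi'/\nu$ and
$$x''=a(\varphi,\nu s)\sin x,\qquad \varphi''=(1-\cos x)\,\partial_1a(\varphi,\nu s).$$
For every $\omega\in\mathbb R$, these are the Euler–Lagrange equations of
$$\mathcal L_\omega=\tfrac12x'^2+\tfrac12(\varphi'-\nu\omega)^2+(1-\cos x)a.$$
The torus $\{x=y=0,\ I=\omega\}$ is invariant, with frequency $\Omega=\nu(\omega,1)$. An orbit *crosses at* $\theta\in\mathbb R^2$ if $x\equiv\pi\pmod{2\pi}$ when $(\varphi,t)=\theta$.

Throughout, $|\mu|<\mu_0$. We reduce $\mu_0$ finitely many times, each time in a way that depends only on $\sigma$ and $R$. The constants in §2.1 and §2.2 also depend only on $\sigma$ and $R$.

### 2.1 Construction

Let $x_0(s)=4\arctan e^s$ and $\psi=\operatorname{sech}s$, so that $\psi''=\psi\cos x_0$. Put the origin of $s$ at $t=\theta_2$. On $s\le0$ we seek
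$$x=x_0+\xi,\qquad \varphi=\theta_1+\Omega_1s+\eta,\qquad \xi(0)=\eta(0)=0.$$
For $v=(\xi,\eta)$ and $\gamma\in\{\frac12,\frac9{10}\}$, set
$$\|v\|_\gamma=\sup e^{\gamma|s|}(|\xi|+|\xi'|)+\sup e^{2\gamma|s|}|\eta'|.$$
The equations of motion become the fixed point equation $v=\mathcal Tv$:
$$\begin{aligned}
\xi(s)&=\psi(s)\int_0^s\psi(r)^{-2}\Bigl(\int_{-\infty}^r\psi F\Bigr)dr,\qquad F=a\sin x-\sin x_0-\xi\cos x_0,\\
\eta'(s)&=\int_{-\infty}^s(1-\cos x)\,\partial_1a .
\end{aligned}\tag{2}$$
Here $a$ is evaluated at $\theta+\Omega s+(\eta,0)$.

To vary $\varepsilon$, we keep $\nu$ fixed and replace $a$ by $\kappa a$, with $\kappa$ near $1$. Allow complex $\mu,\kappa,g$ and $|\operatorname{Im}\theta_i|<\sigma$, and put $b=|\mu|+|\kappa-1|$. On a small fixed ball, $\mathcal T$ is holomorphic, and (2) gives
$$\|\mathcal Tv\|_\gamma\le C(b+\|v\|_\gamma^2).$$
By Cauchy's estimate, for small $b$ the map $\mathcal T$ is a $\frac12$-contraction of a smaller fixed ball, in either norm. Its fixed point satisfies $\|v\|_{9/10}\le Cb$ and is unique in the $\|\cdot\|_{1/2}$ ball. By this uniqueness, nearby choices of $\nu$ give the same orbit after rescaling time.

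Call this half-orbit $\Gamma^-_\omega(\theta)$. The same construction on $s\ge0$ gives $\Gamma^+_\omega(\theta)$, along which $x\to2\pi$. For real parameters, each half-orbit crosses only at $\theta$, and $x'>0$ there.

Let $S^\pm_\omega(\theta)$ be their $\mathcal L_\omega$-actions. Define
$$L_\omega=S^-_\omega+S^+_\omega,\qquad 
\alpha^\pm_\omega(\theta)=\lim_{t\to\pm\infty}(\varphi-\omega t)=\theta_1-\omega\theta_2+\eta^\pm(\pm\infty).$$
The function $L_\omega$ is real analytic on $\mathbb T^2$. We often omit the subscript $\omega$.

### 2.2 Amplitudes

Consider $Y''=a(\vartheta+\Omega s)Y$. Its Riccati equation $m'=m^2-a$ has a unique solution uniformly close to $1$. It is obtained by contraction from
$$m(s)-1=\int_s^\infty e^{-2(r-s)}\bigl(a-1-(m-1)^2\bigr)\,dr. \tag{3}$$
By uniqueness it has the form $m(\vartheta+\Omega s)$, with $m$ a function on $\mathbb T^2$. We may assume $|m-1|\le\frac1{10}$. The solution $Y=\exp(-\int_0^sm)$ decays as $s\to+\infty$.

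Take $\vartheta=\theta+(\eta^\pm(\pm\infty),0)$, $X^-=x^-$ and $X^+=x^+-2\pi$. Then $X^\pm=O(e^{-0.9|s|})$ and $\eta^\pm-\eta^\pm(\pm\infty)=O(e^{-1.8|s|})$. Hence the Wronskians $w^\pm=((X^\pm)'+mX^\pm)Y$ satisfy
$$(w^\pm)'=\bigl((X^\pm)''-a(\vartheta+\Omega s)X^\pm\bigr)Y=O(e^{-2.7|s|})\,Y.$$
Integrating, and using $w^+(+\infty)=0$, gives constants $\lambda^\pm$ with
$$w^-=\lambda^-+O(e^{-|s|}),\qquad (X^+)'+mX^+=O(e^{-2.7s}),\qquad X^+/Y=-\lambda^++O(e^{-s}). \tag{4}$$
The $\lambda^\pm$ are bounded and holomorphic in $(\mu,\kappa)$. At $(0,1)$ we have $\lambda^-=8$ and $\lambda^+=4$. So for real parameters we may assume $1\le\lambda^\pm\le10$. They are continuous in all parameters, because the limits in (4) are uniform.

Now return to the time origin $t=0$. For $\alpha\in\mathbb R$ and $n\in\mathbb Z^2$, define
$$Y_\alpha(s)=\exp\Bigl(-\int_0^sm(\alpha+\nu\omega r,\nu r)\,dr\Bigr),\qquad 
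\rho^\pm(\theta)=\log\lambda^\pm(\theta)\mp\log Y_{\alpha^\pm(\theta)}(\theta_2/\nu),$$
$$\beta_n=2\pi(n_1-\omega n_2),\qquad B_n(\alpha)=\log Y_\alpha(-2\pi n_2/\nu).$$
Periodicity gives $Y_{\alpha+\beta_n}(s)=e^{-B_n(\alpha)}Y_\alpha(s-2\pi n_2/\nu)$. Therefore
$$\begin{gathered}
\alpha^\pm(\theta+2\pi n)=\alpha^\pm(\theta)+\beta_n,\qquad 
\rho^\pm(\theta+2\pi n)=\rho^\pm(\theta)\pm B_n(\alpha^\pm(\theta)),\\
B_{n+e}(\alpha)=B_e(\alpha)+B_n(\alpha+\beta_e)\qquad(n,e\in\mathbb Z^2).
\end{gathered}\tag{5}$$

### 2.3 Regularity in the frequency

Let $\mathcal G$ be the class of smooth functions $F(\omega,z)$ that are real analytic in $z$ for each $\omega$, and that locally satisfy the Gevrey-2 bounds
$$|\partial^jF|\le C^{|j|+1}(|j|!)^2$$
in all variables. This class is closed under differentiation, integration in a $z$-variable over a compact interval, and composition in the $z$-variables.

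It is also closed under solving $F=0$ for some of the $z$-variables when the corresponding Jacobian is invertible. This follows from the analytic and the Gevrey implicit function theorems [18].

**Lemma 1.** *The functions $S^\pm$ are smooth in $(\omega,\theta,\varepsilon,\mu,g)$. For fixed $g$, the functions $\nabla L$, $\alpha^\pm$, $m$, $B_n$ and $\rho^-$ belong to $\mathcal G$, with $\varepsilon,\mu$ among the variables $z$. For fixed $\varepsilon$, the derivative $\partial_\omega\eta^\pm(\pm\infty)$ is bounded uniformly in $\omega$ and $\theta$.*

*Proof.* Suppose that functions $F_N$, $N\ge1$, are bounded and holomorphic for $|\operatorname{Im}\Omega_1|<\sigma/N$, with the other variables in a fixed complex domain. Suppose also that $|F_{N+1}-F_N|\le Ce^{-cN}$ on the smaller domain. Then $\lim F_N\in\mathcal G$, by Cauchy's estimates and the inequality $\sum_NN^je^{-cN}\le C^{j+1}j!$. This also holds for Banach-valued functions.

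Replace $\mu$ by $\mu\mathbf 1_{|s|\le N}$ in (2) and (3). The preceding estimates then hold uniformly for $|\operatorname{Im}\Omega_1|<\sigma/N$, and give holomorphic $v_N$, $m_N$ and $w_N^-$.

The integrands defining $\mathcal T_N$ and $\mathcal T_{N+1}$ differ only where $|s|>N$, and $\|v_N\|_{9/10}\le C$. Hence
$$\|v_{N+1}-v_N\|_{1/2}\le2\|(\mathcal T_{N+1}-\mathcal T_N)v_N\|_{1/2}\le Ce^{-0.4N}.$$
The integral operator in (3) has norm at most $1$ for the norm $\sup e^{-|s|}|\cdot|$. Consequently
$$|m_{N+1}(s)-m_N(s)|\le Ce^{|s|-0.4N},\qquad |w^-_{N+1}(s)-w^-_N(s)|\le Ce^{3|s|-0.4N}.$$
Taking $s=-N/10$ and using (4) gives $|\lambda^-_{N+1}-\lambda^-_N|\le Ce^{-N/10}$.

For real $\Omega_1$, the same estimates with $\infty$ in place of $N+1$ identify the limits as $v$, $m$ and $\lambda^-$. So these belong to $\mathcal G$, with bounds uniform in $\Omega_1$. The same Cauchy estimates give joint smoothness when $g$ varies.

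The assertions now follow from the definitions, from differentiation under the action integrals, and from formula (6) below. ∎

We shall use two first variation formulas. If two orbit segments meet at a crossing $\theta$, the $\theta$-gradient of the sum of their actions is
$$\Pi_{\rm in}-\Pi_{\rm out},\qquad \Pi=\Bigl(\varphi',\,-\frac{x'^2+\varphi'^2}{2\nu}\Bigr). \tag{6}$$
When $x'>0$ on both sides, this vanishes exactly when the segments join into an orbit. Also,
$$\partial_\omega S^\pm=\nu\int s\,(\eta^\pm)''\,ds=\mp\nu\,\eta^\pm(\pm\infty). \tag{7}$$

## 3. Long passages

**Lemma 2.** *Fix $\varepsilon,\mu,g$. There is $T_0$ such that the following holds for all $\theta,\zeta\in\mathbb R^2$ with $T=(\zeta_2-\theta_2)/\nu>T_0$. All error terms are uniform as $T\to\infty$.*

*(a) The equation $\alpha^+_\varpi(\theta)=\alpha^-_\varpi(\zeta)$ has a unique solution $\varpi$, and*
$$\varpi=\frac{\zeta_1-\theta_1}{\zeta_2-\theta_2}+O(1/T).$$

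*(b) There is an orbit segment from $x=-\pi$ at $\theta$ to $x=\pi$ at $\zeta$, depending smoothly on $(\theta,\zeta)$. Modulo $2\pi$ in $x$, its two halves are $o(1)$-close in $C^1$ to $\Gamma^+_\varpi(\theta)$ and $\Gamma^-_\varpi(\zeta)$. We call it the passage of frequency $\varpi$.*

*(c) Its $\mathcal L_\omega$-action is*
$$A_\omega(\theta,\zeta)=S^+_\omega(\theta)+S^-_\omega(\zeta)+Q+E,$$
*where $Q\ge(\varpi-\omega)^2$, $Q=0$ if $\varpi=\omega$, and*
$$E=(1+o(1))\exp\bigl(\rho^+_\varpi(\theta)+\rho^-_\varpi(\zeta)\bigr).$$

*Proof.* (a) By Lemma 1, $\alpha^-_w(\zeta)-\alpha^+_w(\theta)$ equals $\zeta_1-\theta_1-w\nu T$ plus a function of $w$ that is bounded in $C^1$.

(b) Let $\alpha$ be the common phase in (a). Use coordinates $Z=(X,\varphi-\alpha-\varpi t)$, and shift $s$ so that the time interval is $[0,T]$. Then
$$\mathcal L_\varpi=\tfrac12|Z'|^2+U(Z,s),$$
where $\nabla U(0,s)=0$ and the $Z$-derivatives of $U$ are bounded. The two half-orbits satisfy $Z^+=O(e^{-0.9s})$ and $Z^-=O(e^{-0.9(T-s)})$ in $C^1$.

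Let $\bar Z$ be $Z^++Z^-$, corrected by an affine function of size $O(e^{-0.9T})$ so that it has the required endpoints. It solves $Z''=\nabla U$ up to $O(e^{-0.9T})$, because
$$\nabla U(Z^++Z^-)-\nabla U(Z^+)-\nabla U(Z^-)=O(|Z^+||Z^-|).$$

For variations $(\xi,\eta)$ vanishing at both ends, use the squared norm $\int(\xi'^2+\xi^2+\eta'^2)$. We claim that the second variation at $\bar Z$ is uniformly coercive.

On $[0,T/2]$, the coefficient of $\xi^2$ is $1-2\operatorname{sech}^2s+O(\mu)+o(1)$. With $k=(\log\tanh s)'>0$,
$$\int_0^{T/2}(\xi'^2-2\xi^2\operatorname{sech}^2s)=\int_0^{T/2}(\xi'-k\xi)^2+(k\xi^2)(T/2)\ge0.$$
So $\int(\xi'^2+(1-2\operatorname{sech}^2s)\xi^2)$ is at least $\int\xi^2$. It is also at least $\int(\xi'^2-\xi^2)$, and therefore at least $\frac13\int(\xi'^2+\xi^2)$.

The coefficients of $\xi\eta$ and $\eta^2$ are $O(\mu e^{-0.9s})$, and $|\eta(s)|\le\sqrt s\,\|\eta'\|_2$. These terms are absorbed when $\mu_0$ is small, independently of $\varepsilon$. The interval $[T/2,T]$ is symmetric, which proves the claim.

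The third variation is $O(T^{5/2})$. Hence the action is uniformly convex on the ball of radius $T^{-3}$ about $\bar Z$. Its differential at $\bar Z$ is $O(T^{3/2}e^{-0.9T})$. It therefore has a unique critical point $Z$ in this ball, at distance of that order from $\bar Z$. Using the differential equation to bound second derivatives, we get
$$\|Z-Z^+-Z^-\|_{C^1}=O(e^{-0.85T}). \tag{8}$$
Nondegeneracy and uniqueness give smooth dependence on the endpoints.

(c) Let $Z_0,Z_1$ be solutions on the same interval. Apply the trapezoid rule to the action along the segment joining them. This gives
$$\int\mathcal L_\varpi(Z_1)-\int\mathcal L_\varpi(Z_0)=\tfrac12\bigl[(Z_1'+Z_0')\cdot(Z_1-Z_0)\bigr]+O\Bigl(\int|Z_1-Z_0|^3\Bigr).$$
Use this for $(Z^+,Z)$ on $[0,T/2]$, for $(Z^-,Z)$ on $[T/2,T]$, for $(0,Z^+)$ on $[T/2,\infty)$, and for $(0,Z^-)$ on $(-\infty,T/2]$. Combining the four identities with (8), we obtain
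$$E:=A_\varpi-S^+_\varpi(\theta)-S^-_\varpi(\zeta)=\bigl((Z^+)'\cdot Z^--(Z^-)'\cdot Z^+\bigr)(T/2)+O(e^{-1.3T}).$$
The second components contribute $O(e^{-1.8T})$. By (4), the first components contribute
$$-X^+\bigl((X^-)'+mX^-\bigr)+O(e^{-1.8T})=(1+o(1))\lambda^+\lambda^-e^{-\int_0^Tm}.$$
The product $\lambda^+\lambda^-e^{-\int_0^Tm}$ equals $\exp(\rho^+_\varpi(\theta)+\rho^-_\varpi(\zeta))$ and is at least $e^{-1.1T}$. This proves the formula for $E$.

Finally, integrating $\mathcal L_\omega-\mathcal L_\varpi$ gives $A_\omega=\Lambda(\varpi)+E$, where
$$\Lambda(w)=S^+_w(\theta)+S^-_w(\zeta)+\nu(w-\omega)(\zeta_1-\theta_1)-\tfrac12\nu^2(w^2-\omega^2)T.$$
By (7), $\Lambda'(w)=\nu(\alpha^-_w(\zeta)-\alpha^+_w(\theta))$. Thus $\Lambda'(\varpi)=0$, and $\Lambda''\le-2$ for large $T$. Take $Q=\Lambda(\varpi)-\Lambda(\omega)$. ∎

## 4. A criterion for instability

The action of a broken homoclinic orbit with two crossings is
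$$W_\omega(\theta,\zeta)=S^-_\omega(\theta)+A_\omega(\theta,\zeta)+S^+_\omega(\zeta)=L_\omega(\theta)+L_\omega(\zeta)+Q+E. \tag{9}$$
We regard $L_\omega$ as a function on $\mathbb R^2$, and $W_\omega$ as a function on $\{T>T_0\}\subset\mathbb R^4$.

A **gate** for a smooth function is a set $K_+\times K_-$, in some orthogonal splitting of the variables, with the following properties.

- Each $K_\pm$ is a compact domain with smooth boundary. One factor may be zero-dimensional.
- The gradient points strictly outward on $\partial K_+\times K_-$.
- The gradient points strictly inward on $K_+\times\partial K_-$.

A nondegenerate critical point gives a gate: take small balls of equal radius in the positive and negative eigenspaces of the Hessian.

A **well** is a compact set $K$ such that either the minimum or the maximum over $K$ is not attained on $\partial K$. A well also gives a gate: intersect $K$ with a suitable regular sublevel or superlevel set.

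Call $\omega$ **blocked** if neither $L_\omega$ nor $W_\omega$ has a gate.

**Proposition 3.** *If no $\omega\in\mathbb R$ is blocked, then (1) is globally unstable.*

*Proof.* Choose a gate for each $\omega$. Replace its incoming and outgoing half-orbits by passages. By (6) and Lemma 2(b), the gradient changes arbitrarily little if these passages are long and have frequencies close to $\omega$. So there is an open interval $J_\omega\ni\omega$, of length less than $1$, such that the gate inequalities persist for all sufficiently long passages with frequencies in $J_\omega$. Translating the gate by $2\pi\mathbb Z^2$ does not affect this.

By compactness of intervals, we can choose sequences $\omega_i$ and $w_i\in J_{\omega_i}\cap J_{\omega_{i+1}}$ such that $(w_i)$ contains the prescribed sequence $(I_j)$ as a subsequence. Repetitions are allowed.

Translate the corresponding gates successively. By Lemma 2(a), we can make all passages from gate $i$ to gate $i+1$ as long as we wish, with frequency as close to $w_i$ as we wish. In the same way, fix an initial crossing far before the first gate.

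Fix also a final crossing in gate $N+1$. The total $\mathcal L_0$-action is then a smooth function near the product of the first $N$ gates. Write this product as $\mathbf K_+\times\mathbf K_-$. The negative gradient flow enters through the faces of $\mathbf K_+$ and exits transversally through the faces of $\mathbf K_-$.

Suppose there were no critical point. Then every trajectory would exit, at a time depending continuously on its starting point. Restricting the exit map to $\{\mathrm{pt}\}\times\mathbf K_-$ and projecting would retract the compact manifold $\mathbf K_-$ onto its boundary. This is impossible.

So a critical point exists, and by (6) it defines an orbit segment. A diagonal argument as $N\to\infty$ gives an orbit through all the gates. In the middle of the $i$-th connecting passage, $I$ is as close to $w_i$ as we prescribed. This proves the first property.

For the second property, choose $w_i\to+\infty$. The oscillation of $I$ along a passage is uniformly bounded by Lemma 2(b), so $I(t)\to+\infty$. ∎

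## 5. Proof of Theorem A

We use parametric transversality [19]. If $F$ is a smooth submersion from an open subset of $\mathcal X_\sigma\times\mathbb R^d$ to $\mathbb R^k$, then $0$ is a regular value of $F(g,\cdot)$ for a residual set of $g$.

First apply this, for each rational $\omega$, to
$$(g,\alpha)\mapsto\bigl(\partial_1g(\alpha,0),\ \partial_1g(\alpha+\omega,1)\bigr).$$
For generic $g$ these maps have no zeros. Lines of irrational slope are dense in $\mathbb T^2$, so for generic $g$:
$$\partial_1g\ \text{does not vanish identically on any line }\varphi=\alpha+\omega t. \tag{10}$$

Next consider the open set of $(g,\varepsilon,\mu,\omega,\theta^0,\dots,\theta^4)$ on which the five functionals $\partial_gL(\theta^i)$ are linearly independent. On this set,
$$F=\bigl(L(\theta^i)-L(\theta^0)\bigr)_{i=1}^4$$
is a submersion. So for generic $g$, zero is a regular value of $F(g,\cdot)$.

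Fix $g$ with both properties. Suppose that, for some $\varepsilon,\omega$ and $\mu\ne0$, the function $L$ has five distinct global minimum points $\theta^i\in\mathbb T^2$. They give analytic homoclinic orbits $(x_i,\varphi_i)$, and
$$\partial_gL(\theta^i)[h]=\mu\int_{\mathbb R}(1-\cos x_i)\,h(\varphi_i,\nu s)\,ds.$$
These functionals are nonzero finite measures without atoms, carried by the curves $s\mapsto(\varphi_i(s),\nu s)$ in $\mathbb T^2$.

Two such curves meet in a countable set, unless $\varphi_i\equiv\varphi_j$ after a translation by $2\pi\mathbb Z^2$. In that case the equation for $\varphi''$ gives
$$(\cos x_i-\cos x_j)\,\partial_1g\equiv0$$
along the curve, so one of the two analytic factors vanishes identically. If it is the first, the crossings coincide and $\theta^i=\theta^j$. If it is the second, then $\varphi_i''=0$, which contradicts (10).

The five measures are therefore mutually singular. Since $\mathcal X_\sigma$ is dense in $C(\mathbb T^2)$, they are linearly independent on $\mathcal X_\sigma$. Hence the differential of $F(g,\cdot)$ has rank $4$ at this point. But its $\theta$-derivatives vanish, and only the three variables $\varepsilon,\mu,\omega$ remain. This is a contradiction.

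Thus $L$ always has at most four global minimum points on $\mathbb T^2$. A small disc about one of them is a well, and Proposition 3 applies. ∎

## 6. Two computations for Arnold's example

From now on, after a shift of $\varphi$, we take $g=\cos\theta_1+\cos\theta_2$ and $\sigma=1$. Put
$$\chi(w)=\int_{\mathbb R}2\operatorname{sech}^2s\,\cos(ws)\,ds=\frac{2\pi w}{\sinh(\pi w/2)}>0,\qquad \chi(0)=4.$$

**Lemma 4.** *Let $\varepsilon>0$, $\omega\in\mathbb R$ and $0<|\mu|<\mu_0$.*

*(a) The point $\theta=0$ is critical for $L_\omega$. Uniformly in $\varepsilon$ and $\omega$,*
$$D_\omega(\varepsilon,\mu):=\det\operatorname{Hess}L_\omega(0)=\mu^2\bigl(\chi(\nu\omega)\chi(\nu)+O(\mu)\bigr).$$

*(b) The function $L_\omega$ is not constant.*

*Proof.* (a) The symmetry $(x,\varphi,t)\mapsto(2\pi-x,-\varphi,-t)$ gives $S^+(\theta)=S^-(-\theta)$. So $L$ is even. It is also uniformly bounded and holomorphic in $(\theta,\mu)$. The Schwarz lemma gives
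$$L=8+\mu\bigl(\chi(\Omega_1)\cos\theta_1+\chi(\Omega_2)\cos\theta_2\bigr)+O(\mu^2)$$
on $|\operatorname{Im}\theta_i|<1$, and (a) follows.

(b) Let $\delta=1/(1+|\Omega_1|)$. Keep $\theta$ and $\Omega$ real, take $\kappa=1$, and allow complex $\mu$. In (2), replace $x_0(s)$ and $\psi(s)$ by $x_0(s+u)$ and $\psi(s+u)$, where
$$|\operatorname{Re}u|<\delta,\qquad d:=\pi/2-|\operatorname{Im}u|>\delta.$$
With $\tau=\min(1,|s|+d)$, we have $|\psi|\asymp e^{-|s|}/\tau$, with absolute constants. Use the norm
$$\|v\|=\sup e^{|s|/2}(|\xi|+\tau|\xi'|)+\sup e^{|s|}\tau^2|\eta'|/d.$$
On the unit ball, $|\eta|\le C$ and $|\eta'|\le C/\tau$. Moreover,
$$|F|\le C(|\mu|+\|v\|^2)\,\tau^{-2}e^{-|s|/2}.$$
Hence $\psi(r)^{-2}\int_{-\infty}^r\psi F$ is bounded by $C(|\mu|+\|v\|^2)e^{|r|/2}$. Integration from $0$ to $s$ gains a factor $\min(1,|s|)\le\tau$. So the first component of $\mathcal Tv$ has norm at most $C(|\mu|+\|v\|^2)$.

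The integrand in the second component is a sum of terms $\mu G_\pm e^{\pm i\Omega_1s}$, with
$$|G_\pm|\le C\tau^{-2}e^{-|s|},\qquad |G_\pm'|\le C\tau^{-3}e^{-|s|}.$$
If $|\Omega_1|\ge1$, one integration by parts bounds its integral by $C|\mu|\,d\,\tau^{-2}e^{-|s|}$. If $|\Omega_1|\le1$, the same bound is immediate, since $d\ge\frac12$.

Thus $\|\mathcal Tv\|\le C(|\mu|+\|v\|^2)$ with an absolute constant. As in §2.1, both half-orbits exist and are holomorphic in $u$, and in $\mu$ on a fixed disc.

The jump $\Delta(u)=(\eta^-)'(0)-(\eta^+)'(0)$ is $O(1/\delta)$ on this disc. By the Schwarz lemma,
$$\Delta(u)=-\mu\,\chi(\Omega_1)\sin(\theta_1-\Omega_1u)+O(\mu^2/\delta).$$
Take $\theta_1=\pi/2$ and let $u\to i(\pi/2-\delta)$. The modulus of the first term tends to
$$|\mu|\,\chi(\Omega_1)\cosh\bigl(\Omega_1(\pi/2-\delta)\bigr)\ge c|\mu|/\delta.$$
So $\Delta\not\equiv0$ for $0<|\mu|<\mu_0$.

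Now suppose that $L$ is constant. By (6), every $\Gamma^-(\theta)$ continues as $\Gamma^+(\theta)$. For small real $u$, the backward half-orbit just constructed, extended slightly if necessary, crosses $x=\pi$ at a time near $0$. By uniqueness it is one of the $\Gamma^-$, so it continues as a $\Gamma^+$. By uniqueness again, this continuation is the forward half-orbit with parameter $u$. Hence $\Delta(u)=0$ for small real $u$, and so $\Delta\equiv0$. This is a contradiction. ∎

**Lemma 5.** *Let $\omega=p/q$ in lowest terms, with $q\ge1$, and let $B=B_{(p,q)}$. Then $B$ is $2\pi/q$-periodic, and*
$$\max_\alpha|\partial_\alpha B(\alpha)|\ge e^{-Cq}.$$
*The constant $C$ is uniform for $(\omega,\varepsilon,\mu)$ in compact sets on which $\varepsilon>0$ and $0<|\mu|<\mu_0$.*

*Proof.* Since $\beta_{(p,q)}=0$, the last identity in (5) gives $B(\alpha+\beta_e)=B(\alpha)$ for all $e$. This proves periodicity.

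Put $V(s)=\mu g(\alpha+\nu\omega s,\nu s)$ and $T=2\pi q/\nu$, so that $B=\int_0^Tm\,ds$. Let $G(s)$ be the diagonal of the Green function of $-\partial_s^2+1+V$ on $\mathbb R$. Then
$$G=Y_\alpha^2\int_{-\infty}^sY_\alpha^{-2},\qquad G'=1-2mG.$$
The function $\dot m=\mu\partial_\mu m$ satisfies $\dot m'=2m\dot m-V$. Hence $(\dot mG)'=\dot m-VG$, and
$$\mu\partial_\mu B=\int_0^TVG\,ds.$$

The kernel of $(-\partial_s^2+1)^{-1}$ is $\frac12e^{-|s-r|}$, and $|V|\le2|\mu|<1$. So the Neumann series for $G$ converges absolutely. Expanding $V$ into exponentials, we find that the coefficient of $e^{iq\alpha}$ in $B$ is
$$T\sum_{j\ge1}\frac{(-1)^{j-1}}j\Bigl(\frac\mu2\Bigr)^j\sum_{(n^l)}\int_{\mathbb R}\prod_{l=1}^j\frac1{1+(u+n^l\cdot\Omega)^2}\,\frac{du}{2\pi}. \tag{11}$$
The inner sum runs over nearest-neighbour paths in $\mathbb Z^2$ from $n^0=0$ to $n^j=(q,-p)$.

Such paths exist only if $j\ge|p|+q$ and $j\equiv|p|+q\pmod2$. Therefore all terms in (11) have the same sign.

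Keep just one path, of length $j=|p|+q$, along which $|n^l\cdot(\omega,1)|\le1+|\omega|$. A staircase following the segment from $0$ to $(q,-p)$ has this property. The part $|u|\le1$ of its integral already contributes at least $e^{-Cq}$ in modulus. ∎

## 7. Blocked frequencies are rigid

**Proposition 6.** *Let $\varepsilon>0$ and $0<|\mu|<\mu_0$, and let $\omega$ be irrational and blocked. There is a real analytic $f:\mathbb R\to\mathbb R$ with the following properties.*

*(i) For every $e\in\mathbb Z^2$, the function $f(\alpha+\beta_e)-f(\alpha)+B_e(\alpha)$ is constant.*

*(ii) Over some interval there is an analytic arc $\theta(\alpha)$ of critical points of $L$ with*
$$\alpha^-(\theta(\alpha))=\alpha,\qquad \rho^-(\theta(\alpha))=f(\alpha).$$

*Proof.* **Step 1: a strip.** By Lemma 4(b), $L$ has a regular value $c$ strictly between its extreme values. No component of $\{L=c\}\subset\mathbb T^2$ is contractible, since a lift would bound a well. So the components of $\{L<c\}$ are essential annuli.

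Lift the closure of one of them to a strip $\Sigma\subset\mathbb R^2$. It is invariant under a translation $2\pi k$, with $k\in\mathbb Z^2\setminus\{0\}$, and the quotient is compact. Since $\omega$ is irrational, we can choose the sign of $k$ so that $\ell:=\beta_k>0$. By (5), the functions $\alpha^\pm$ are proper on $\Sigma$.

Let $L_*=\min_\Sigma L$ and $M=\Sigma\cap\{L=L_*\}$. The set $M$ lies in the interior of $\Sigma$. Moreover $\alpha^\pm(M)=\mathbb R$: if $\alpha_1$ were omitted, then $\Sigma\cap\{\alpha_1\le\alpha^\pm\le\alpha_1+\ell\}$ would be a well.

Define
$$f^\pm(\alpha)=\min\{\rho^\pm(\theta):\theta\in M,\ \alpha^\pm(\theta)=\alpha\},$$
$$F_n(\alpha)=f^+(\alpha+\beta_n)+f^-(\alpha)-B_n(\alpha).$$
The functions $f^\pm$ are locally bounded and lower semicontinuous. By (5), $f^\pm(\alpha+\ell)=f^\pm(\alpha)\pm B_k(\alpha)$, and $F_n$ is $\ell$-periodic.

**Step 2: $F_n$ is asymptotically constant.** Suppose $f^+$ is continuous at $\alpha_0+\beta$ and at $\alpha_1+\beta$. Let $n$ run through a sequence with $n_2\to+\infty$ and $\beta_n\to\beta$. We claim that
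$$F_n(\alpha_1)-F_n(\alpha_0)\to0. \tag{12}$$

Suppose not. After passing to a subsequence and possibly exchanging the indices, we have $F_n(\alpha_1)\ge F_n(\alpha_0)+\delta$ for some $\delta>0$. By periodicity we may assume $\alpha_1<\alpha_0<\alpha_1+\ell$. On the compact set
$$K=\{(\theta,\zeta)\in\Sigma^2:\ \alpha_1\le\alpha^-(\zeta)\le\alpha_1+\ell,\ \ |\alpha^+(\theta)-\alpha^-(\zeta)-\beta|\le1\},$$
consider
$$\widetilde W_n(\theta,\zeta)=W_\omega(\theta,\zeta+2\pi n)-2L_*=(L(\theta)-L_*)+(L(\zeta)-L_*)+Q+E.$$
For large $n_2$, all four terms are nonnegative.

Take $\theta,\zeta\in M$ realizing $f^+(\alpha_0+\beta_n)$ and $f^-(\alpha_0)$. This pair lies in $K$ and has $\varpi=\omega$. Hence
$$\min_K\widetilde W_n\le(1+o(1))e^{F_n(\alpha_0)}, \tag{13}$$
which is exponentially small in $n_2$.

Since $W_\omega$ has no well, the minimum is attained at some $(\theta_n,\zeta_n)\in\partial K$. By (13), a subsequence converges to a point $(\theta_\infty,\zeta_\infty)\in M\times M$. Also by (13), the frequency of the corresponding passage differs from $\omega$ by an exponentially small amount. It follows that
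$$\alpha^+(\theta_n)-\alpha^-(\zeta_n)-\beta_n=O(n_2|\varpi-\omega|)\to0.$$
So the only constraint that can be active is the one on $\alpha^-(\zeta_n)$. Along a further subsequence, $\alpha^-(\zeta_n)=\alpha_*\in\{\alpha_1,\alpha_1+\ell\}$.

The function $B_n$ has Lipschitz constant $O(n_2^2)$ in $(\alpha,\omega)$. We may therefore replace $\varpi$ by $\omega$ in the formula for $\log E$, with error $o(1)$. Using (5) and the continuity of $f^+$ at $\alpha_*+\beta$,
$$\begin{aligned}
\log E&=\rho^+(\theta_\infty)+\rho^-(\zeta_\infty)-B_n(\alpha_*)+o(1)\\
&\ge f^+(\alpha_*+\beta)+f^-(\alpha_*)-B_n(\alpha_*)+o(1)\\
&=F_n(\alpha_1)+o(1).
\end{aligned}$$
This contradicts (13), and proves (12).

**Step 3: the functional equation.** Put $f=f^-$. By (5),
$$F_n(\alpha+\beta_e)-F_{n+e}(\alpha)=f(\alpha+\beta_e)-f(\alpha)+B_e(\alpha). \tag{14}$$
Fix $e,\alpha_0,\alpha_1$. A real-valued lower semicontinuous function is continuous at a residual set of points. So we can choose $\beta$ such that $f^+$ is continuous at both points $\alpha_i+\beta_e+\beta$. Since $\omega$ is irrational, there is a sequence with $n_2\to+\infty$ and $\beta_n\to\beta$.

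Apply (12) to each term on the left of (14). It follows that the right side has the same value at $\alpha_0$ and $\alpha_1$. This proves (i).

**Step 4: analyticity.** The bounded set
$$\{\theta\in M:\ 0\le\alpha^-(\theta)\le1,\ \rho^-(\theta)=f(\alpha^-(\theta))\}$$
is definable in the o-minimal structure $\mathbb R_{\rm an}$, and $\alpha^-$ maps it onto $[0,1]$. In this structure, definable surjections have definable sections, and definable functions of one variable are analytic off a finite set [20]. This gives (ii).

In particular, $f$ is analytic on some interval. The numbers $\beta_e$ are dense in $\mathbb R$, so (i) makes $f$ analytic everywhere. ∎

## 8. Proof of Theorem B

**Lemma 7.** *Let $\Psi_i\in\mathcal G$ be countably many functions on an open set $O\subset\mathbb R\times\mathbb R^d$. Suppose that they have a common zero $(\omega,z)$ for uncountably many $\omega$. Then there is a Gevrey-2 curve $z(\omega)$, defined on an open interval and with graph in $O$, such that for uncountably many $\omega$ we have $\Psi_i(\omega,z(\omega))=0$ for all $i$.*

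*Proof.* We use induction on $d$, the case $d=0$ being trivial. We may assume that $O$ is a box. If, for uncountably many $\omega$, all the functions $\Psi_i(\omega,\cdot)$ vanish identically, take a constant curve.

Otherwise, for uncountably many $\omega$ there is a common zero at which some $\Psi_i(\omega,\cdot)$ vanishes to finite order. At this point, some derivative $P=\partial_z^j\Psi_i$ satisfies $P=0$ and $\partial_{z_l}P\ne0$ for some $l$.

By the implicit function theorem and second countability, all such points lie on countably many $\mathcal G$-graphs. Each graph expresses one coordinate $z_l$ in terms of $\omega$ and the other coordinates. One of these graphs contains common zeros for uncountably many $\omega$. Restrict the $\Psi_i$ to it and apply the induction hypothesis. ∎

**Proposition 8.** *The set of $\omega$ that are blocked for at least one pair $z=(\varepsilon,\mu)$, with $\varepsilon>0$ and $0<|\mu|<\mu_0$, is countable.*

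*Proof.* Suppose that uncountably many irrational $\omega$ are blocked. For each of them choose a corresponding $z$, and take the function $f$ and the arc given by Proposition 6.

**Step 1: a common formula for $f$.** The gradient $\nabla L$ vanishes on the arc. Since $L$ is analytic and nonconstant, not all its higher derivatives vanish there. So some $P=\partial_\theta^jL$, with $|j|\ge1$, vanishes on the arc and has $\nabla P\ne0$ at one of its points. At that point, $(\alpha^-,P)$ are local coordinates in $\theta$.

Near this point in $(\omega,z,\theta)$-space, the set $\{P=0\}$ is therefore a graph
$$\theta=\Theta(\omega,z,\alpha),\qquad \alpha^-(\Theta)=\alpha,\qquad \Theta\in\mathcal G,$$
over a box $O\times J$ on which $\mu\neq0$. Countably many such charts cover all possible points. So one chart serves for uncountably many $\omega$.

Put $h=\rho^-\circ\Theta\in\mathcal G$. For each of these pairs $(\omega,z)$, we have $h(\omega,z,\cdot)=f$ on a subinterval of $J$. By analyticity, this holds on all of $J$.

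Fix an interval $[\alpha_0-2r,\alpha_0+2r]\subset J$, and put $J_0=[\alpha_0-r,\alpha_0+r]$. For each irrational $\omega$ there are vectors $e^\pm\in\mathbb Z^2$, with positive second components, such that
$$0<\beta_{e^+}<r,\qquad -r<\beta_{e^-}<0.$$
Passing to an uncountable subset and shrinking $O$, we may assume that $e^\pm$ are fixed and that these inequalities hold throughout $O$. For $\alpha\in J_0$, define
$$\Psi_\pm(\omega,z,\alpha)=\partial_\alpha\bigl[h(\omega,z,\alpha+\beta_{e^\pm})-h(\omega,z,\alpha)+B_{e^\pm}(\alpha)\bigr].$$
By Proposition 6(i), both functions vanish identically in $\alpha$ at all our pairs $(\omega,z)$.

**Step 2: passing to rational frequencies.** Apply Lemma 7 to the functions $\Psi_\pm(\cdot,\cdot,\alpha)$ with $\alpha\in J_0$ rational. We obtain a real Gevrey-2 curve $z(\omega)$ such that $\Psi_\pm(\omega,z(\omega),\cdot)\equiv0$ for uncountably many $\omega$.

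These $\omega$ have an irrational accumulation point $\omega_*$ in the domain of the curve. All $\omega$-derivatives of $\Psi_\pm(\omega,z(\omega),\alpha)$ vanish at $\omega_*$. For $\omega$ near $\omega_*$, Taylor's formula gives, uniformly in $\alpha\in J_0$,
$$|\Psi_\pm(\omega,z(\omega),\alpha)|\le\inf_NC^{N+1}N!\,|\omega-\omega_*|^N\le C'e^{-c/|\omega-\omega_*|}.$$
There are infinitely many reduced fractions with $|p/q-\omega_*|<q^{-2}$. At the parameters $(p/q,z(p/q))$ we therefore have
$$|\Psi_\pm|\le C'e^{-cq^2}\quad\text{on }J_0. \tag{15}$$

**Step 3: summing over a cycle.** Work at these parameters, and start from any $\alpha\in J_0$. Add $\beta_{e^+}$ if the current point is at most $\alpha_0$, and add $\beta_{e^-}$ otherwise. This walk stays in $J_0\cap(\alpha+\frac{2\pi}q\mathbb Z)$. So it enters a cycle of length $O(q)$, through some point $\tilde\alpha$.

Let $n$ be the sum of the vectors $e^\pm$ used along the cycle. Then $\beta_n=0$ and $n_2>0$, so $n=j(p,q)$ for some integer $j\ge1$.

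Sum the corresponding values of $\Psi_\pm$ along the cycle. The terms involving $h$ cancel. By (5) and the periodicity in Lemma 5, the remaining terms add up to
$$\partial_\alpha B_n(\tilde\alpha)=j\,\partial_\alpha B_{(p,q)}(\alpha).$$
So (15) gives
$$|\partial_\alpha B_{(p,q)}(\alpha)|\le Cq\,e^{-cq^2}\qquad(\alpha\in J_0).$$
For large $q$, the interval $J_0$ contains a full period of $B_{(p,q)}$. Also $z(p/q)\to z(\omega_*)$, a point where $\mu\ne0$. This contradicts the lower bound $e^{-Cq}$ of Lemma 5. ∎

**End of the proof of Theorem B.** Let $\mathcal E$ be the countable set in Proposition 8. Suppose that $\mu\ne0$ and that $D_\omega(\varepsilon,\mu)\ne0$ for every $\omega\in\mathcal E$. Then each $L_\omega$ with $\omega\in\mathcal E$ has a nondegenerate critical point, and hence a gate. So no frequency is blocked, and (1) is globally unstable by Proposition 3.

Each $D_\omega$ is real analytic on $(0,\infty)\times(-\mu_0,\mu_0)$. It remains to check that it does not vanish identically on the curves in the theorem. Its zeros on each such curve are then countable, and so is their union over $\omega\in\mathcal E$. We use Lemma 4(a).

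(a) Fix $\mu\ne0$. As $\varepsilon\to\infty$, we have $\chi(\nu\omega)\chi(\nu)\to16$. So $D_\omega\ne0$ for large $\varepsilon$, provided the absolute constant $\mu_0$ is small enough.

(b) Fix $\varepsilon$. The coefficient of $\mu^2$ in $D_\omega$ is $\chi(\nu\omega)\chi(\nu)>0$.

(c) Suppose that $D_\omega$ vanished identically on uncountably many curves $\mu=\varepsilon^p$. Then $D_\omega(\varepsilon,\cdot)$ would have uncountably many zeros for some small $\varepsilon$, contrary to (b). So each $\omega\in\mathcal E$ excludes only countably many exponents $p$. ∎
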